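\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ll}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\Cc}{\mathcal C}
\newcommand{\1}{\mathbf 1}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\sca}[1]{\langle#1\rangle}
\newcommand{\tr}{{\rm tr}}
\newcommand{\htop}{h_{\rm top}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\lip}{Lip}
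\DeclareMathOperator{\vol}{vol}

\subjclass[2020]{37F31, 37D35 (primary), 30C65, 37B40 (secondary)}
\keywords{Quasiregular maps, Equilibrium states, Transfer operator, Entropy}

\begin{document}

\title{Equilibrium states of quasiregular maps of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the transfer operator of a quasiregular map whose degree $d$ exceeds its inner dilatation $K_I$. The tool is a global estimate on conformal energies, modelled on the pluripotential method of Bianchi and Dinh. In dimension 2 we prove that the entropy is $\log d$, that the measure of maximal entropy is unique, and that every H\"older weight with a pressure gap has a unique equilibrium state, which is exponentially mixing. No smoothness, expansion or uniform quasiregularity is required, and the condition $d>K_I$ is sharp. The same holds in higher dimensions under an assumption on the branch set, which is satisfied by all $\Cc^1$ maps and all uniformly quasiregular maps, and which cannot be omitted. For an arbitrary quasiregular map, we improve Gromov's upper bound for the entropy to $\log\max(d,K_I)$.
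\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\noindent
{\bf Notation.}
The letter $M$ stands for a closed, connected, oriented Riemannian manifold of dimension $k\geq2$ and volume $1$. The norms $\|\cdot\|_p$, and integrals in which no measure is indicated, refer to the volume $\vol$. We write $\sca{\nu,g}$ for the integral of $g$ against a measure $\nu$, $\Omega(g)$ for $\max g-\min g$, and $\1$ for the constant function $1$. Constants $C$ may change from line to line.

Let $f\colon M\to M$ be quasiregular and non-constant. Its degree is $d$, its local index is $i(x,f)$, and its branch set is $B_f=\{x: i(x,f)\geq 2\}$. We put
\[
J_n:=\det Df^n,\qquad S_ng:=\sum_{j=0}^{n-1}g\circ f^j,\qquad f_*g(y):=\sum_{x\in f^{-1}(y)}i(x,f)\,g(x).
\]
The topological entropy is $\htop(f)$, and $\Ent_f(\nu)$ is the entropy of an invariant probability measure $\nu$. The space $\W$ and the capacity $\capa$ are defined in Section \ref{ss:qr}.

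\section{Introduction and results}

A continuous map $f\colon M\to M$ is \emph{quasiregular} if it belongs to $W^{1,k}$ and satisfies $\|Df\|^k\leq K\det Df$ almost everywhere for some constant $K$. We only consider non-constant maps; they are branched coverings. The \emph{inner dilatation} $K_I(f)$ is the essential supremum of $\|(Df)^{-1}\|^k\det Df$. The sequence $K_n:=K_I(f^n)$ is sub-multiplicative, and we set
\[
\kappa:=\lim_{n\to\infty}K_n^{1/n},\qquad\text{so that}\qquad 1\leq\kappa\leq K_I(f).
\]
The map is \emph{uniformly quasiregular} if $(K_n)$ is bounded.

The model case is a rational map of degree $d\geq 2$. It has entropy $\log d$ and a unique measure of maximal entropy \cite{Gro,Lyu,FLM,Man}, and every H\"older weight whose pressure exceeds its maximum has a unique equilibrium state \cite{DU1,Prz}. Sun-Yang \cite{SY} (for $k=2$) and Bergweiler \cite{Ber} found that much of the topological Fatou-Julia theory survives for quasiregular maps of spheres under the sole condition $d>K_I(f)$. We address the problem of whether the ergodic theory survives as well. To our knowledge this was open already for $k=2$ and the zero weight, where neither the value of the entropy nor the existence of a measure of maximal entropy was known. The iterates have unbounded distortion and $Df$ is only measurable, so that both Koebe's theorem and Pesin theory are unavailable.

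When $k\geq 3$ the branch set is large, and the following assumption is needed:

\medskip\noindent
{\bf (A)}\qquad every ergodic measure which charges $B_f$ is carried by a periodic orbit.

\medskip\noindent
It always holds when $k=2$. In any dimension it holds if $f$ is of class $\Cc^1$, or if $\kappa=1$, hence for uniformly quasiregular maps; see Proposition \ref{p:A}. Here is our main result.

\begin{theorem}\label{t:main}
Let $f\colon M\to M$ be a quasiregular map satisfying {\bf (A)} and $d>\kappa$. Let $\phi\colon M\to\R$ be H\"older continuous and such that
\[
\Omega(\phi)<\log (d/\kappa)\qquad\text{or}\qquad P(\phi)>\max\phi+\log\kappa .
\]
Then $P(\phi)=\log\lam$, and $\phi$ has a unique equilibrium state $\mu_\phi$. This measure is exact and exponentially mixing for H\"older observables, and its support is the Julia set of $f$. It is equivalent to a conformal measure $m_\phi$, towards which the weighted preimages of every point outside a set of capacity zero equidistribute.
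\end{theorem}

Let us explain the terms. The \emph{pressure} $P(\phi)$ is the supremum of $\Ent_f(\nu)+\sca{\nu,\phi}$ over the invariant probability measures, and the \emph{equilibrium states} are the measures which attain it. The \emph{transfer operator} and its \emph{scaling ratio} are
\[
\Ll g=\Ll_\phi g:=f_*(e^\phi g)\qquad\text{and}\qquad \lam=\lam_\phi:=\limsup_{n\to\infty}\Big(\int\Ll^n\1\Big)^{1/n}.
\]
Note that $de^{\min\phi}\leq\lam\leq de^{\max\phi}$. A probability measure $m$ is \emph{conformal} if $\Ll^*m=\lam m$. Following \cite{Ber}, a point is in the \emph{Julia set} if, for each of its neighbourhoods $U$, the complement of $\bigcup_{n\geq1} f^n(U)$ has capacity zero.

\begin{corollary}\label{c:dim2}
A $K$-quasiregular map of the $2$-sphere of degree $d>K$ has topological entropy $\log d$ and a unique measure of maximal entropy.
\end{corollary}

This applies to the composition of any rational map of degree $d$ with any $K$-quasiconformal homeomorphism, $K<d$. It also applies to the maps $z\mapsto|z|^{2\beta-2}z^2+c$ of \cite{BSTV}, for all $c$ and $1/2<\beta<2$. Both conclusions can fail when $d=K$. When $k\geq3$ and {\bf (A)} is dropped, the entropy can be smaller than $\log d$; see Section \ref{ss:examples}. In that last situation we still construct $\mu_\phi$, but we do not determine the equilibrium states.

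One step of the proof needs neither {\bf (A)} nor a condition on the degree.

\begin{theorem}\label{t:upper}
For every quasiregular map $f\colon M\to M$ and every continuous weight $\phi$,
\[
P(\phi)\leq\max\big(\log\lam_\phi,\ \max\phi+\log\kappa\big).
\]
In particular, $\htop(f)\leq\log\max(d,K_I(f))$.
\end{theorem}

The bound available so far was Gromov's inequality $\htop(f)\leq\log d+k\log K$, proved in detail by Kangasniemi-Okuyama-Pankka-Sahlsten \cite{Gro,KOPS}. Recall that $K_I\leq K^{k-1}$.

The closest earlier work concerns uniformly quasiregular maps and the zero weight. Okuyama-Pankka \cite{OP} constructed a balanced mixing measure for these maps, and its entropy is studied in \cite{KOPS}; see \cite{FM} for a recent example. Our purpose is to remove both restrictions. For non-smooth branched coverings, non-constant weights have been treated under expansion hypotheses \cite{Li,DPTUZ}; see also \cite{HP}. For differentiable maps there are theories based on non-uniform expansion, for instance \cite{OV,Buz,PV,DL}, which do not reach Sobolev maps.

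\medskip

Our approach comes from the work of Bianchi-Dinh \cite{BD} on endomorphisms of projective spaces. These authors give up the control of individual inverse branches. They differentiate $\Ll^ng$ as a whole, sort the terms according to the time at which the derivative hits the weight, and bound each term by the push-forward of a fixed form. This dominates $dd^c\Ll^ng$ by a geometric series of currents. In our setting there are no second derivatives and no currents. Their role is taken by the conformal energy of the $k$-th root. For Lipschitz $g>0$ and $\phi$, the estimate reads
\begin{equation}\label{e:intro}
\big\|\nabla(\Ll^ng)^{1/k}\big\|_k\leq \big(K_ne^{n\max\phi}\big)^{1/k}\big\|\nabla g^{1/k}\big\|_k+\lip(\phi)\sum_{j=1}^n\Big(K_je^{j\max\phi}\int\Ll^{n-j}g\Big)^{1/k}.
\end{equation}
After normalization by $\lam^n$, the series is geometric exactly when $\lam>\kappa e^{\max\phi}$. We borrow two further devices from \cite{BD}: the weight is regularized at a scale depending on the time, and it is switched off during a fixed number $N$ of steps.

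Unlike in \cite{BD}, the functions $\lam^{-n}\Ll^n\1$ need not be bounded. We therefore work up to sets of small capacity, and conclude by a coupling argument as in \cite{You}. The contraction of Dirichlet-type energies by unweighted push-forwards was used in \cite{DS,DKW,OP}. For Theorem \ref{t:upper}, we show that the series in \eqref{e:intro} also bounds the number of separated orbits. This replaces the isoperimetric step of Gromov's argument.

\medskip\noindent
{\bf Organization of the paper.}
Section \ref{s:prelim} contains the basic energy inequality and the discussion of {\bf (A)}. In Section \ref{s:existence} we construct the conformal measure and prove the convergence of $\lam^{-n}\Ll^ng$. Theorems \ref{t:upper} and \ref{t:main} are proved in Section \ref{s:properties}, which ends with the examples.

\section{Conformal energies and some comparison principles}\label{s:prelim}

\subsection{Quasiregular maps and capacity}\label{ss:qr}
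Let $\W:=W^{1,k}(M)\cap\Cc^0(M)$, with the norm $\|u\|_\W:=\|u\|_k+\|\nabla u\|_k$. The Poincar\'e inequality says that $\|u-\int u\|_\W\leq C\|\nabla u\|_k$.

For $E\subset M$, let $\capa(E)$ be the infimum of $\int(|u|^k+|\nabla u|^k)$ over the $u\in W^{1,k}$ with $u\geq1$ near $E$. This capacity is countably sub-additive and vanishes on points, and smooth functions $u$ suffice when $E$ is compact \cite[Ch.\,2]{HKM}. Clearly
\begin{equation}\label{e:cheb}
\capa\{|u|>s\}\leq s^{-k}\|u\|_\W^k\qquad\text{for }u\in\W,\ s>0.
\end{equation}

We use the following classical facts about a quasiregular map $F\colon M\to M$. They pass from $\R^k$ to $M$ through almost isometric charts.

\smallskip\noindent
{\bf (Q1)} The map $F$ is open and discrete, the local index is multiplicative under composition, and $F_*\1=\deg F$. The compact sets $B_F$ and $F(B_F)$ have zero volume, and they are finite if $k=2$. Images and preimages of null sets are null. Almost everywhere, $F$ is differentiable and $\det DF>0$. We have $\int F_*g=\int g\det DF$ \cite[Ch.\,I--II]{Ric}, and $\det DF\in L^p$ for some $p>1$ \cite{ME}.

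\smallskip\noindent
{\bf (Q2)} The operator $F_*$ preserves $\Cc^0$ and $\W$. Outside $F(B_F)$ the local inverses of $F$ are quasiconformal, and $\nabla F_*u$ is given by the chain rule. See \cite[Ch.\,14]{HKM} and \cite[Sec.\,5]{KP}; one passes from smooth $u$ to $u\in\W$ by approximation.

\smallskip\noindent
{\bf (Q3)} Put $a_0:=(2K_I(F))^{-1/(k-1)}$ and $a(x):=a_0\, i(x,F)^{1/(k-1)}$. Then $F$ is $a_0$-H\"older continuous, and for each $x$ there is $C_x$ with $\dist(F(x),F(y))\leq C_x\dist(x,y)^{a(x)}$ for all $y$ \cite[III.1.11 and III.4.7]{Ric}.

\smallskip\noindent
{\bf (Q4)} There is $c_0>0$ such that, for all small $\eps>0$, if $v\in\W$ vanishes outside a ball of radius $2\eps$ and $v\geq1$ on a continuum of diameter at least $\eps$, then $\int|\nabla v|^k\geq c_0$ \cite[Lemma 5.9]{MRV}.

\subsection{Comparison of energies at different times}
For a covector $\xi$ at $x$, define $|\xi|_n:=|\xi\circ(Df^n(x))^{-1}|$. This is the length of $\xi$ measured at time $n$. By the chain rule and the definition of $K_j$, for $w\in\W$, $\psi$ Lipschitz and $0\leq j\leq n$, we have almost everywhere
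\begin{equation}\label{e:compare}
|dw|_n^k\,J_n\leq K_n|\nabla w|^k\qquad\text{and}\qquad|d(\psi\circ f^{n-j})|_n^k\,J_n\leq K_j\lip(\psi)^kJ_{n-j}.
\end{equation}
Here $K_0=1$ and $J_0=\1$. For $w\geq0$, set $T_nw:=\big((f^n)_*(w^k)\big)^{1/k}$.

\begin{lemma}\label{l:energy}
If $w\in\W$ and $w\geq0$, then $T_nw\in\W$ and $\int|\nabla T_nw|^k\leq\int|dw|_n^k\,J_n$.
\end{lemma}

\begin{proof}
Suppose first that $w>0$. Then $T_nw\in\W$ by {\bf (Q2)}. Near a point outside $f^n(B_{f^n})$, let $g_\sigma$ be the inverse branches of $f^n$ and put $w_\sigma:=w\circ g_\sigma$. Then $(T_nw)^k=\sum_\sigma w_\sigma^k$, and H\"older's inequality gives
\[
|\nabla T_nw|\leq(T_nw)^{1-k}\sum_\sigma w_\sigma^{k-1}|\nabla w_\sigma|\leq\Big(\sum_\sigma|\nabla w_\sigma|^k\Big)^{1/k}.
\]
As $|\nabla w_\sigma|=|dw|_n\circ g_\sigma$, we get $|\nabla T_nw|^k\leq(f^n)_*(|dw|_n^k)$ almost everywhere, and we integrate. In general, apply this to $w+\delta$ and let $\delta\to0$. The functions $T_n(w+\delta)$ converge uniformly to $T_nw$, and the energy is lower semicontinuous.
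\end{proof}

\begin{corollary}\label{c:split}
For $u\in\W$ and $n\geq0$, we can write $T_n|u|=a+w$, where $a$ is a constant,
\[
0\leq a\leq C_n\|u\|_\W\qquad\text{and}\qquad\|w\|_\W^k\leq CK_n\|\nabla u\|_k^k .
\]
The constant $C$ depends only on $M$, and $C_n$ is independent of $u$.
\end{corollary}

\begin{proof}
Take $a:=\int T_n|u|$. The bound on $w$ follows from Lemma \ref{l:energy}, \eqref{e:compare} and the Poincar\'e inequality. Moreover $a^k\leq\int|u|^kJ_n$. Since $J_n\in L^p$ for some $p>1$ and $W^{1,k}$ embeds in $L^q$ for all $q<\infty$, the bound on $a$ follows.
\end{proof}

\subsection{Invariant measures and the branch set}

\begin{proposition}\label{p:A}
Assumption {\bf (A)} holds if $k=2$, or if $f$ is of class $\Cc^1$, or if $\kappa=1$.
\end{proposition}

\begin{proof}
Let $\nu$ be ergodic with $\nu(B_f)>0$. If $k=2$, then $B_f$ is finite, so $\nu$ has an atom and is periodic. In the other cases we prove the following.

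\medskip\noindent
{\bf Claim.} There are an iterate $F$ of $f$ and an $F$-ergodic component $\nu'$ of $\nu$ such that $\nu'$-almost every $x$ is the center of a closed ball $B$ for which the diameter of $F^j(B)$ tends to $0$.

\medskip
This suffices. Indeed, take such a point $x$ which is recurrent and generic for $\nu'$. Then $F^j(B)\subset B$ for some $j\geq1$. The nested compact sets $F^{ij}(B)$ shrink to a periodic point, whose cycle attracts $x$. So $\nu'$, and hence $\nu$, is periodic.

Assume that $f$ is $\Cc^1$, and take $F=f$. On $B_f$ we have $\det Df=0$, hence $Df=0$. Put $\ell(x):=\eta+\sup_{B(x,\eta)}\|Df\|$. For $\eta$ small we have $\sca{\nu,\log\ell}<0$. By Birkhoff's theorem, the products $\ell(x)\cdots\ell(f^{j-1}(x))$ tend to $0$ for almost every $x$. The Claim follows from the mean value inequality.

Assume that $\kappa=1$. The integral $\sca{\nu,\log i(\cdot,f^N)}=N\sca{\nu,\log i(\cdot,f)}$ grows linearly in $N$, while $\log K_N=o(N)$. So for $F:=f^N$ with $N$ large, the exponent in {\bf (Q3)} satisfies $\sca{\nu',\log a}>0$ for some $F$-ergodic component $\nu'$. Given $C>1$, set $b(x):=a(x)$ if one can take $C_x=C$, and $b(x):=a_0$ otherwise. For $C$ large enough, we have $\sca{\nu',\log b}>0$ and
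\[
\dist(F(x),F(y))\leq C\dist(x,y)^{b(x)}\qquad\text{for all }x,y.
\]
Put $t_j:=-\log\dist(F^j(x),F^j(y))$ and $A_j:=b(x)\cdots b(F^{j-1}(x))$. By induction,
\[
t_j/A_j\geq t_0-(A_1^{-1}+\dots+A_j^{-1})\log C.
\]
For $\nu'$-almost every $x$ the sequence $A_j$ grows exponentially. Thus $t_j\geq A_j$ for all $j$ once $y$ is close enough to $x$, which proves the Claim.
\end{proof}

\section{Existence of the conformal measure and of the density}\label{s:existence}

In this section {\bf (A)} is not used. The weight $\phi$ is $\alpha$-H\"older continuous, $0<\alpha\leq1$, and
\begin{equation}\label{e:gap}
\lam>\kappa e^{\max\phi}.
\end{equation}
Adding a constant to $\phi$, we assume that $\max\phi=0$. We fix $\gamma$ with $\kappa<\gamma<\lam$, so that $n^pK_n=o(\gamma^n)$ for every $p$. We write $\Omega:=\Omega(\phi)$ and $L:=\lam^{-1}\Ll$. For $g\geq0$ and $N\geq0$,
\begin{equation}\label{e:off}
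e^{-N\Omega}(f^N)_*g\leq\Ll^Ng\leq(f^N)_*g.
\end{equation}

\subsection{Main statement and first step of the proof}

\begin{theorem}\label{t:conv}
There are a conformal measure $m$ with $m\leq C\capa$ on Borel sets, a Borel set $E$ of capacity zero, and a Borel function $\rho$, finite and positive outside $E$, such that
\[
L^ng\to\sca{m,g}\rho\quad\text{pointwise outside $E$ and in $L^1(m)$, for every $g\in\Cc^0$.}
\]
Moreover, there is $0<\vartheta<1$ such that, for all $g\in\Cc^\alpha$ and $n\geq0$,
\begin{equation}\label{e:rate}
\big\|L^n(\rho g)-\sca{m,\rho g}\rho\big\|_{L^1(m)}\leq C\vartheta^n\|g\|_{\Cc^\alpha}.
\end{equation}
\end{theorem}

We begin with the measure. For a positive measure $\nu$, define
\[
\|\nu\|_\tr:=\sup\big\{\sca{\nu,|u|^k}:\ u\in\W,\ \|u\|_\W\leq1\big\}.
\]
This quantity is sub-additive and lower semicontinuous for weak convergence, and $\|\vol\|_\tr\leq1$. By inner regularity, $\nu\leq C\|\nu\|_\tr\capa$ on Borel sets. The construction below is a variant of Patterson's; compare \cite{DU2}.

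\begin{proposition}\label{p:conformal}
There exists a conformal measure $m$ with $\|m\|_\tr<\infty$.
\end{proposition}

\begin{proof}
By \eqref{e:off}, we have $\sca{(\Ll^*)^N\nu,|u|^k}\leq\sca{\nu,(T_N|u|)^k}$. So Corollary \ref{c:split} gives
\[
\|(\Ll^*)^N\nu\|_\tr\leq CK_N\|\nu\|_\tr+C_N\,\nu(M)\qquad\text{for all }N\geq0.
\]
Put $\sigma_n:=(\Ll^*)^n\vol$ and $z_n:=\sigma_n(M)=\int\Ll^n\1$. Choosing $N\geq 1$ with $CK_N\leq\gamma^N$ and iterating, we obtain
\begin{equation}\label{e:sigma}
\|\sigma_n\|_\tr\leq C\sum_{j=0}^n\gamma^{n-j}z_j.
\end{equation}
Take $\gamma<s<\lam$ and set $Z_n:=\sum_{j\leq n}s^{-j}z_j$. Then $Z_n\to\infty$ and $\limsup Z_n^{1/n}=\lam/s$, so $\liminf Z_{n+1}/Z_n\leq\lam/s$. We can thus choose $n=n(s)$ so that $Z_n\to\infty$ and $Z_{n+1}/Z_n\to1$ as $s\to\lam$. The probability measure $m_s:=Z_n^{-1}\sum_{j\leq n}s^{-j}\sigma_j$ satisfies
\[
s^{-1}\Ll^*m_s-m_s=Z_n^{-1}\big(s^{-n-1}\sigma_{n+1}-\sigma_0\big).
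\]
The total variation of this measure is at most $(Z_{n+1}-Z_n+1)/Z_n$, which tends to $0$. By \eqref{e:sigma}, we also have $\|m_s\|_\tr\leq C/(1-\gamma/s)$. Any limit value of $m_s$ as $s\to\lam$ has the required properties.
\end{proof}

We fix such a measure $m$. The identity $\sca{m,Lg}=\sca{m,g}$ extends to non-negative Borel functions, so $L$ is a contraction of $L^1(m)$.

\subsection{An estimate for the energy of $\Ll^ng$}
Since $\phi$ is only H\"older continuous, we measure energies up to a multiplicative error.

\begin{definition}
For a continuous function $g>0$, put
\[
I(g):=\sup_{0<t\leq1}\ t^{k/\alpha}\inf\Big\{\int|\nabla u|^k:\ u\in\W,\ u>0,\ |\log(u^k/g)|\leq t\Big\}.
\]
For $A>0$, let $\K_A$ be the set of continuous $g>0$ with $\sca{m,g}=1$ and $I(g)\leq A$.
\end{definition}

We have $I(cg)=cI(g)$ for constants $c>0$, and $I(\1)=0$. If $\|\psi\|_{\Cc^\alpha}\leq H$ and $0<t\leq1$, the function $\psi_t(x):=\inf_y\big(\psi(y)+C_Ht^{-1/\alpha}\dist(x,y)\big)$ satisfies, for a suitable $C_H$,
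\begin{equation}\label{e:approx}
\psi-t\leq\psi_t\leq\psi\qquad\text{and}\qquad\lip(\psi_t)\leq C_Ht^{-1/\alpha}.
\end{equation}

\begin{lemma}\label{l:I}
{\rm (i)} If $\|\psi\|_{\Cc^\alpha}\leq H$, then $I(e^\psi g)\leq C_H\big(I(g)+\int g\big)$.

{\rm (ii)} There is $C_*\geq1$ such that $I\big(g_1-\frac12\min(g_1,g_2)\big)\leq C_*\big(I(g_1)+I(g_2)\big)$.
\end{lemma}

\begin{proof}
(i) If $u$ is admissible for $g$ with error $t/2$, then $u\exp(\psi_{t/2}/k)$ is admissible for $e^\psi g$ with error $t$. Its energy is at most $C_H(\int|\nabla u|^k+t^{-k/\alpha}\int g)$.

(ii) The function $\Phi(s_1,s_2):=(s_1^k-\frac12\min(s_1,s_2)^k)^{1/k}$ on $(0,\infty)^2$ satisfies $\Phi^k\geq s_1^k/2$. Hence $\Phi$ is Lipschitz, and $\log\Phi^k$ is a $3$-Lipschitz function of $(\log s_1^k,\log s_2^k)$ for the maximum norm. If $u_i$ is admissible for $g_i$ with error $t/3$, then $\Phi(u_1,u_2)$ is admissible for $g_1-\frac12\min(g_1,g_2)$ with error $t$.
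\end{proof}

The next proposition is the general form of \eqref{e:intro}.

\begin{proposition}\label{p:key}
Let $\phi'\leq0$ be a weight with $\|\phi'\|_{\Cc^\alpha}\leq H$. For all continuous $g>0$ and $n\geq0$,
\[
I(\Ll_{\phi'}^ng)\leq C_H\Big(\gamma^nI(g)+\sum_{j=1}^n\gamma^j\int\Ll_{\phi'}^{n-j}g\Big).
\]
\end{proposition}

\begin{proof}
Fix $0<t\leq1$ and a positive $u\in\W$ with $|\log(u^k/g)|\leq t/2$. By \eqref{e:approx}, there are functions $\phi_j$ with $\phi'-t/(4j^2)\leq\phi_j\leq\phi'$ and $\lip(\phi_j)\leq C(j^2/t)^{1/\alpha}$. Set
\[
V:=\sum_{j=1}^n\phi_j\circ f^{n-j}\qquad\text{and}\qquad w:=ue^{V/k}\in\W.
\]
The ratio of $w^k$ and $ge^{S_n\phi'}$ lies in $[e^{-t},e^t]$. So $T_nw$ is admissible for $\Ll_{\phi'}^ng$ with error $t$. Expanding $dw$ and using H\"older's inequality with the summable weights $j^{-2}$, we get
\[
|dw|_n^k\leq Ce^V|du|_n^k+Cu^ke^V\sum_{j=1}^nj^{2k}|d(\phi_j\circ f^{n-j})|_n^k.
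\]
As $\phi'\leq0$, we have $e^V\leq1$ and $u^ke^V\leq Cge^{S_{n-j}\phi'}$ for every $j$. We multiply by $J_n$, apply \eqref{e:compare}, and integrate. Since $\int ge^{S_{n-j}\phi'}J_{n-j}=\int\Ll_{\phi'}^{n-j}g$, Lemma \ref{l:energy} yields
\[
\int|\nabla T_nw|^k\leq CK_n\int|\nabla u|^k+Ct^{-k/\alpha}\sum_{j=1}^nj^{2k+2k/\alpha}K_j\int\Ll_{\phi'}^{n-j}g.
\]
It remains to take the infimum over $u$, multiply by $t^{k/\alpha}$, and take the supremum over $t$.
\end{proof}

\subsection{Uniform bounds}
To control the integrals in Proposition \ref{p:key}, we switch the weight off during $N$ steps. The constant $C$ in the next lemma is independent of $N$ and $A$.

\begin{lemma}\label{l:flat}
Let $g\in\K_A$ and $N\geq0$. There are a constant $a$ and $w\in\W$ such that $a+w>0$, $\|w\|_\W^k\leq CK_NA$, and
\begin{gather}
e^{-1-N\Omega}(a+w)^k\leq\Ll^Ng\leq e\,(a+w)^k,\label{e:flat1}\\
(\lam^N/e)^{1/k}-C\|w\|_\W\leq a\leq(e^{1+N\Omega}\lam^N)^{1/k}+C\|w\|_\W.\label{e:flat2}
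\end{gather}
In particular,
\begin{equation}\label{e:flat3}
\int L^Ng\leq Ce^{N\Omega}+C\lam^{-N}K_NA .
\end{equation}
Furthermore, $g\leq v^k$ for some positive $v\in\W$ with $\|v\|_\W^k\leq C(1+A)$.
\end{lemma}

\begin{proof}
Choose $u>0$ with $|\log(u^k/g)|\leq1$ and $\int|\nabla u|^k\leq2A$, and write $T_Nu=a+w$ as in Corollary \ref{c:split}. Then \eqref{e:flat1} follows from \eqref{e:off}. By Proposition \ref{p:conformal}, $a$ differs from $\|a+w\|_{L^k(m)}$ by at most $C\|w\|_\W$. Since $\sca{m,\Ll^Ng}=\lam^N$, integrating \eqref{e:flat1} against $m$ gives \eqref{e:flat2}. Integrating it against the volume then gives \eqref{e:flat3}. For the last assertion, take $N=0$ and $v:=e^{1/k}(a+w)$.
\end{proof}

\begin{proposition}\label{p:LY}
There are $0<\theta<1$ and $C_0\geq1$ such that, for all $A>0$, $g\in\K_A$ and $n\geq0$,
\[
\int L^ng\leq C_0(1+\theta^nA)\qquad\text{and}\qquad I(L^ng)\leq C_0(1+\theta^nA).
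\]
The second inequality remains true with $\lam^{-1}\Ll_{\phi+\psi}$ in place of $L$, for any $\psi\leq0$ with $\|\psi\|_{\Cc^\alpha}\leq1$.
\end{proposition}

\begin{proof}
Fix $\theta$ with $\gamma/\lam<\theta<1$. Put $x_n:=\int L^ng$ and $y_n:=I(L^ng)$. Proposition \ref{p:key} gives
\begin{equation}\label{e:y}
y_n\leq C\Big(\theta^nA+\sum_{j=1}^n(\gamma/\lam)^jx_{n-j}\Big).
\end{equation}
Applying \eqref{e:flat3} to $L^ng\in\K_{1+y_n}$, we get for every $N$
\begin{equation}\label{e:x}
x_{n+N}\leq C_1e^{N\Omega}+C_1\lam^{-N}K_N(1+y_n).
\end{equation}
Suppose that $B\geq1$ and that $x_i\leq B(1+\theta^iA)$ for all $i<n$. Then \eqref{e:y} implies $1+y_n\leq C_2B(1+\theta^nA)$, with $C_2$ independent of $B$, $A$ and $n$.

Choose $N\geq1$ with $C_1C_2\lam^{-N}K_N\leq\theta^N/2$. Then choose $B\geq2C_1e^{N\Omega}$, independent of $A$, so that $x_i\leq B(1+\theta^iA)$ for $i<N$; this is possible by \eqref{e:flat3}. If this bound holds for all $i<n+N$, then \eqref{e:x} gives
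\[
x_{n+N}\leq B/2+(B/2)\,\theta^N(1+\theta^nA)\leq B(1+\theta^{n+N}A).
\]
By induction the bound holds for all $i$, and the bound on $y_n$ follows.

Finally, $\Ll_{\phi+\psi}^jg\leq\Ll^jg$ when $\psi\leq0$. So by Proposition \ref{p:key}, $I(\lam^{-n}\Ll_{\phi+\psi}^ng)$ is also bounded by the right hand side of \eqref{e:y}, with a larger constant.
\end{proof}

Put $A_1:=2C_0$. If $g\in\K_A$ and $\theta^nA\leq1$, then $L^ng\in\K_{A_1}$. Also, $L^n\1\in\K_{A_1}$ for all $n$.

\begin{lemma}\label{l:minor}
For every $\eps>0$ there are $N\geq1$ and $0<c<1$ such that $\capa\{L^Ng<c\}\leq\eps$ for all $g\in\K_{A_1}$.
\end{lemma}

\begin{proof}
We use Lemma \ref{l:flat}. As $K_N=o(\lam^N)$ and $e^{-1/k}>1/2$, \eqref{e:flat2} gives $a\geq\lam^{N/k}/2$ for $N$ large. Where $|w|\leq a/2$, \eqref{e:flat1} gives $L^Ng\geq c:=4^{-k}e^{-1-N\Omega}$. By \eqref{e:cheb}, the remaining set has capacity at most $CK_N\lam^{-N}$, which tends to $0$.
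\end{proof}

\subsection{Proof of Theorem \ref{t:conv}}

\begin{proposition}\label{p:coupling}
There is $0<\vartheta<1$ with the following property. For $g_1,g_2\in\K_A$ and $n\geq0$, there is a positive $v_n\in\W$ such that
\[
|L^ng_1-L^ng_2|\leq\vartheta^nv_n^k\qquad\text{and}\qquad\|v_n\|_\W\leq C_A.
\]
\end{proposition}

\begin{proof}
Since $m\leq C\capa$, Lemma \ref{l:minor} provides $N$ and $c$ with $m\{L^Ng<c\}\leq1/4$ for all $g\in\K_{A_1}$. Put $A_2:=4C_*A_1$. Choose $n_0$ with $\theta^{n_0}A_2\leq1$, and set $n_1:=n_0+N$.

Take first $g_1,g_2\in\K_{A_2}$. The functions $G_i:=L^{n_1}g_i$ belong to $\K_{A_1}$, and both are at least $c$ on a set of $m$-measure at least $1/2$. Put $q:=\frac12\min(G_1,G_2)$ and $\tau:=\sca{m,q}$, so that $c/4\leq\tau\leq1/2$. By Lemma \ref{l:I}(ii), the functions $g_i':=(G_i-q)/(1-\tau)$ belong to $\K_{A_2}$. Moreover,
\[
L^{n_1}(g_1-g_2)=(1-\tau)(g_1'-g_2').
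\]
We can therefore repeat the construction. Set $\vartheta:=(1-c/4)^{1/n_1}$.

For a general $A$, a bounded number of iterations brings $\K_A$ into $\K_{A_2}$. Together with Proposition \ref{p:LY}, this shows that for every $n$ we can write
\[
L^n(g_1-g_2)=\delta\,(h_1-h_2),\qquad 0<\delta\leq C_A\vartheta^n,\qquad h_1,h_2\in\K_{A'},
\]
where $A'$ depends only on $A$. The last assertion of Lemma \ref{l:flat}, applied to $h_1$ and $h_2$, gives $v_n$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:conv}]
In Proposition \ref{p:coupling}, we have $\sca{m,v_n^k}\leq C_A$ and, by \eqref{e:cheb}, $\capa\{v_n^k>\vartheta^{-n/2}\}\leq C_A\vartheta^{n/2}$. Hence $L^ng_1-L^ng_2$ tends to $0$ exponentially fast, both in $L^1(m)$ and uniformly outside open sets of arbitrarily small capacity.

Apply this to $\1$ and $L\1$. It shows that $L^n\1$ converges to a function $\rho$ in both senses. In particular $\sca{m,\rho}=1$ and $L\rho=\rho$ in $L^1(m)$, and
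\begin{equation}\label{e:cone}
\|L^ng-\rho\|_{L^1(m)}\leq C_A\vartheta^n\qquad\text{for all }g\in\K_A.
\end{equation}
Given $\eps>0$, Lemma \ref{l:minor} applied to $L^{n-N}\1$ gives $\capa\{L^n\1<c\}\leq\eps$ for all $n\geq N$. So $\rho\geq c/2$ outside a set of capacity at most $2\eps$. Thus $0<\rho<\infty$ outside a set of capacity zero.

By Lemma \ref{l:I}(i), every positive Lipschitz function $g$ has $I(g)<\infty$. So $L^ng\to\sca{m,g}\rho$ in $L^1(m)$ and outside a set of capacity zero. Take a countable family of such functions, containing $\1$ and spanning a dense subspace of $\Cc^0$. As $|L^ng|\leq\|g\|_\infty L^n\1$, the convergence extends to all $g\in\Cc^0$, with a single exceptional set $E$.

It remains to prove \eqref{e:rate}. We may assume that $\|g\|_{\Cc^\alpha}\leq1$. Put $G_j:=(g+2)L^j\1$. By Lemma \ref{l:I}(i) and Proposition \ref{p:LY}, the function $G_j/\sca{m,G_j}$ belongs to some $\K_A$ with $A$ independent of $j$ and $g$. So \eqref{e:cone} gives $\|L^nG_j-\sca{m,G_j}\rho\|_{L^1(m)}\leq C\vartheta^n$. Let $j\to\infty$ and use $L\rho=\rho$.
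\end{proof}

\section{Properties of equilibrium states}\label{s:properties}

\subsection{Equidistribution of preimages and mixing}
We keep the setting of Section \ref{s:existence}, and define $m_\phi:=m$ and $\mu_\phi:=\rho m$. The pointwise convergence in Theorem \ref{t:conv} says that
\begin{equation}\label{e:equi}
\lam^{-n}\sum_{x\in f^{-n}(y)}i(x,f^n)\,e^{S_n\phi(x)}\delta_x\longrightarrow\rho(y)\,m_\phi\qquad\text{for all }y\notin E.
\end{equation}

\begin{proposition}\label{p:mixing}
The probability measure $\mu_\phi$ is invariant, non-atomic, exact and equivalent to $m_\phi$. Its support is the Julia set. For $g\in\Cc^\alpha$ and bounded Borel $l$,
\[
\big|\sca{\mu_\phi,g\,(l\circ f^n)}-\sca{\mu_\phi,g}\sca{\mu_\phi,l}\big|\leq C\vartheta^n\|g\|_{\Cc^\alpha}\|l\|_\infty .
\]
\end{proposition}

\begin{proof}
Since $m\leq C\capa$, the measure $m$ has no atom and $\rho>0$ $m$-almost everywhere. We have
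\begin{equation}\label{e:dual}
\sca{\mu_\phi,g\,(l\circ f^n)}=\sca{m,l\,L^n(\rho g)}.
\end{equation}
Taking $g=\1$ gives the invariance, and \eqref{e:rate} gives the mixing estimate. By density, $L^n(\rho g)\to\sca{\mu_\phi,g}\rho$ in $L^1(m)$ for all $g\in L^1(\mu_\phi)$. This means that the conditional expectation of $g$ with respect to $f^{-n}$ of the Borel $\sigma$-algebra tends to $\sca{\mu_\phi,g}$, which is exactness.

Let $U$ be an open set meeting $\supp m$. By \eqref{e:equi}, every $y\notin E$ has an iterated preimage in $U$. So $\supp m$ is contained in the Julia set. On the other hand, $\Ll^*m=\lam m$ implies $f^{-1}(\supp m)\subset\supp m$. The orbit of the open set $M\setminus\supp m$ thus omits $\supp m$, which has positive capacity. This gives the other inclusion.
\end{proof}

Since $\alpha$ can be decreased without changing $m$ and $\rho$, the mixing is exponential for observables of any H\"older exponent.

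\subsection{Upper bound for the pressure}
Here $f$ is any quasiregular map and $\phi$ is any continuous weight. Put $d_n(x,y):=\max_{0\leq j\leq n}\dist(f^j(x),f^j(y))$, and let $B_n(x,r)$ be the open balls of this distance.

\begin{proof}[Proof of Theorem \ref{t:upper}]
It is enough to bound $\Ent_f(\nu)+\sca{\nu,\phi}$ for ergodic $\nu$. If the entropy vanishes, this is at most $\max\phi$. So we assume that it is positive; it is finite by \cite{KOPS}. Fix $0<h<\Ent_f(\nu)$ and $\eta>0$.

By the theorems of Brin-Katok \cite{BK} and Birkhoff, for $\eps>0$ small enough there is a set $Y\subset\supp\nu$ of positive measure such that each $x\in Y$ satisfies, for all large $n$,
\begin{equation}\label{e:typical}
\nu(B_n(x,4\eps))\leq e^{-nh}\qquad\text{and}\qquad S_n\phi(x)\geq n(\sca{\nu,\phi}-\eta).
\end{equation}
We also take $\eps$ so small that {\bf (Q4)} applies and that $|\phi(x)-\phi(y)|\leq\eta$ when $\dist(x,y)\leq2\eps$.

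Let $X_n$ be the set of points $x$ which lie in a continuum $\Gamma$ such that $d_n(x,\cdot)\leq\eps$ on $\Gamma$ and $\dist(f^n(x),f^n(y))=\eps$ for some $y\in\Gamma$. This set is closed, as one sees by taking Hausdorff limits of continua.

\medskip\noindent
{\bf Claim 1.} Every $x\in Y$ belongs to $X_n$ for infinitely many $n$.

\medskip
Given $n_0$, choose $r>0$ with $B(x,r)\subset B_{n_0}(x,\eps)$. Since $\nu(B(x,r))>0$, \eqref{e:typical} provides $n'$ and $y'\in B(x,r)$ with $d_{n'}(x,y')\geq\eps$. On a minimizing geodesic from $x$ to $y'$, let $y$ be the first point with $d_{n'}(x,y)=\eps$, and let $\Gamma$ be the arc from $x$ to $y$. Choose $n\leq n'$ with $\dist(f^n(x),f^n(y))=\eps$. Then $n>n_0$ and $x\in X_n$. This proves Claim 1.

\medskip\noindent
{\bf Claim 2.} For every $x\in X_n$, we have
\[
c_0\eps^k\leq\sum_{j=0}^nK_{n-j}\int_{B_n(x,2\eps)}J_j .
\]

Consider $\chi:=\min\big(1,\max(0,2-d_n(x,\cdot)/\eps)\big)$. The function $d_n(x,\cdot)$ is the maximum of the functions $\psi_j\circ f^j$, where $\psi_j:=\dist(f^j(x),\cdot)$ is $1$-Lipschitz. So $\chi\in\W$, and by \eqref{e:compare}
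\[
|d\chi|_n^k\,J_n\leq\eps^{-k}\sum_{j=0}^nK_{n-j}J_j\quad\text{almost everywhere on }B_n(x,2\eps),
\]
while $d\chi=0$ almost everywhere outside this ball. The function $T_n\chi$ vanishes outside $B(f^n(x),2\eps)$. It is at least $1$ on the continuum $f^n(\Gamma)$, whose diameter is at least $\eps$. Claim 2 now follows from {\bf (Q4)} and Lemma \ref{l:energy}.

\medskip
Let $X_n'$ be the set of $x\in X_n$ which satisfy \eqref{e:typical}. By Claim 1 and the Borel-Cantelli lemma, $\nu(X_n')\geq n^{-2}$ for infinitely many $n$. For such an $n$, let $Q\subset X_n'$ be a maximal set whose points are at mutual $d_n$-distance at least $4\eps$. The balls $B_n(x,4\eps)$, $x\in Q$, cover $X_n'$, so $\#Q\geq n^{-2}e^{nh}$. The balls $B_n(x,2\eps)$ are disjoint, and for $y\in B_n(x,2\eps)$ and $j\leq n$ we have
\[
S_n\phi(x)\leq n\eta+S_j\phi(y)+(n-j)\max\phi .
\]
We multiply the inequality of Claim 2 by $e^{S_n\phi(x)}$ and sum over $x\in Q$. As $\int e^{S_j\phi}J_j=\int\Ll^j\1$, this gives
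\[
c_0\eps^kn^{-2}e^{n(h+\sca{\nu,\phi}-2\eta)}\leq\sum_{j=0}^nK_{n-j}e^{(n-j)\max\phi}\int\Ll^j\1 .
\]
The exponential growth rate of the right hand side is at most $\max(\log\lam,\max\phi+\log\kappa)$. We conclude by letting $\eta\to0$ and $h\to\Ent_f(\nu)$. For the last assertion, use the variational principle and note that $\lam=d$ when $\phi=0$.
\end{proof}

\subsection{Uniqueness of the equilibrium state and end of the proof of Theorem \ref{t:main}}
We return to the setting of Section \ref{s:existence}. The first lemma is the weighted form of \cite[Th.\,1.3]{KOPS}.

\begin{lemma}\label{l:lower}
We have $\Ent_f(\mu_\phi)+\sca{\mu_\phi,\phi}\geq\log\lam-\sca{\mu_\phi,\log i(\cdot,f)}$.
\end{lemma}

\begin{proof}
By \eqref{e:dual}, the conditional measure of $\mu_\phi$ on the fiber $f^{-1}(f(x))$ gives $x$ the mass
\[
p(x)=\frac{i(x,f)\,e^{\phi(x)}\rho(x)}{\lam\,\rho(f(x))}.
\]
The entropy is at least the conditional entropy of the partition into points given the partition into fibers \cite[Ch.\,2]{PU}. That is, $\Ent_f(\mu_\phi)\geq\sca{\mu_\phi,-\log p}$. It is therefore enough to show that $\xi:=\log\rho\circ f-\log\rho$ has mean zero.

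Since $p\leq1$, the function $\xi$ is bounded below. So $n^{-1}S_n\xi\to\sca{\mu_\phi,\xi}\in(-\infty,+\infty]$ almost everywhere. But $n^{-1}S_n\xi=n^{-1}(\log\rho\circ f^n-\log\rho)$ tends to $0$ in measure, by invariance.
\end{proof}

As in \cite{PU,BD}, uniqueness comes from the variation of the scaling ratio with the weight.

\begin{proposition}\label{p:unique}
If $\nu$ is invariant and $\Ent_f(\nu)+\sca{\nu,\phi}\geq\log\lam$, then $\nu=\mu_\phi$.
\end{proposition}

\begin{proof}
Fix $\psi\leq0$ with $\|\psi\|_{\Cc^\alpha}\leq1$. For $0<t\leq1$, put $L_t:=\lam^{-1}\Ll_{\phi+t\psi}$. Set $A:=4C_0$. Take $N\geq1$ with $\theta^NA\leq1$, and $t$ so small that $e^{-tN}\geq1/2$.

Let $g\in\K_A$. Then $\sca{m,L_t^Ng}=\sca{m,e^{tS_N\psi}g}\geq1/2$, and $I(L_t^Ng)\leq2C_0$ by Proposition \ref{p:LY}. So $L_t^Ng/\sca{m,L_t^Ng}$ is again in $\K_A$. Moreover, by \eqref{e:cone},
\[
\sca{m,L_t^Ng}\leq1+t\sum_{j=0}^{N-1}\sca{m,\psi L^jg}+t^2N^2\leq1+tN\sca{\mu_\phi,\psi}+Ct+t^2N^2=:\Lambda,
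\]
with $C$ independent of $N$, $t$ and $g$. Starting from $\1$, we find that $L_t^{nN}\1=c_ng_n$ with $c_n\leq\Lambda^n$ and $g_n\in\K_A$. The integrals $\int g_n$ are bounded, and $L_t^r\1$ is bounded for $r<N$. Hence $\lam_{\phi+t\psi}\leq\lam\Lambda^{1/N}$, and
\begin{equation}\label{e:tangent}
\log\lam_{\phi+t\psi}\leq\log\lam+t\sca{\mu_\phi,\psi}+Ct/N+t^2N.
\end{equation}
On the other hand, $\phi+t\psi\leq0$, so Theorem \ref{t:upper} gives
\[
\log\lam+t\sca{\nu,\psi}\leq P(\phi+t\psi)\leq\max(\log\lam_{\phi+t\psi},\log\kappa).
\]
For $t$ small the left hand side exceeds $\log\kappa$, so it is at most $\log\lam_{\phi+t\psi}$. We compare with \eqref{e:tangent}, divide by $t$, and let $t\to0$ and then $N\to\infty$. This gives $\sca{\nu,\psi}\leq\sca{\mu_\phi,\psi}$. By scaling and adding constants, the inequality holds for all $\psi\in\Cc^\alpha$. So $\nu=\mu_\phi$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
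Each of the two hypotheses on $\phi$ implies \eqref{e:gap}: the first because $\lam\geq de^{\min\phi}$, the second by Theorem \ref{t:upper}. By the same theorem, $P(\phi)\leq\log\lam$.

The measure $\mu_\phi$ is ergodic and non-atomic, so {\bf (A)} gives $\mu_\phi(B_f)=0$. Lemma \ref{l:lower} then shows that $P(\phi)=\log\lam$ and that $\mu_\phi$ is an equilibrium state. It is the only one by Proposition \ref{p:unique}. The other assertions are \eqref{e:equi} and Proposition \ref{p:mixing}.
\end{proof}

Corollary \ref{c:dim2} is the case $\phi=0$, since $\kappa\leq K$ when $k=2$ and {\bf (A)} holds by Proposition \ref{p:A}.

\subsection{Sharpness of the hypotheses}\label{ss:examples}
On the sphere $\R^k\cup\{\infty\}$, we use cylindrical coordinates $(r,\varphi,z)$ around the axis $X=\{r=0\}$. The winding map $W_D(r,\varphi,z):=(r,D\varphi,z)$, $D\geq2$, has degree $D$ and $K_I(W_D^n)=D^n$.

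\begin{example}
The map $W_d$ satisfies {\bf (A)} and $\kappa=d$. Every circle $\{r=r_0,\,z=z_0\}$, $r_0>0$, carries a measure of entropy $\log d$, which is maximal by Theorem \ref{t:upper}. So uniqueness fails. For $k=2$, Shub's map $(r,\varphi)\mapsto(2r,d\varphi)$ also has $K=\kappa=d$. Its non-wandering set is $\{0,\infty\}$, so its entropy is $0$.
\end{example}

\begin{example}
For $k\geq3$ and $D\geq2$, we construct a map with $d=2D$, $\kappa\leq2$ and $\htop(f)=\log(d/2)$. We use the conformal trap of Iwaniec-Martin \cite{IM}.

Let $B$ be the closed unit ball and $B':=\{|x|\geq2\}\cup\{\infty\}$. Choose disjoint closed balls $B_1,\dots,B_D$ in the interior of $B$, centered on $X$. Let $s_i\colon B\to B_i$ be the homotheties of positive ratio, and put $s_0(x):=x/2$ on $B'$. Composing $W_D$ with an orientation-preserving diffeomorphism, we get a map $H$ with no branch value in $B\cup B'$. Let $g_1,\dots,g_D$ be its inverse branches on $B$, and let $g_0$ be one of its inverse branches on $B'$. By the disc theorem \cite[Ch.\,8]{Hir}, there is an orientation-preserving diffeomorphism $\Psi$ of the sphere with $\Psi\circ s_i=g_i$ for $0\leq i\leq D$. The quasiregular map $G:=H\circ\Psi$ has degree $D$ and satisfies
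\[
G=s_i^{-1}\ \text{on }B_i,\qquad G(x)=2x\ \text{for }|x|\geq1,\qquad G^{-1}(B)=B_1\cup\dots\cup B_D.
\]

Set $f:=G\circ W_2$. The map $W_2$ fixes $X$ pointwise, and preserves the distance to each point of $X$. So an orbit of $f$ which leaves $\bigcup B_i$ tends to $\infty$, and every orbit meets the region where $G$ is not conformal at most once. Hence $K_n\leq K_I(G)\,2^n$. Along an orbit which stays in $\bigcup B_i$, the distance to $X$ is expanded at each step, so this orbit lies in $X$. On the set of such orbits, $f$ is conjugate to the full shift on $D$ symbols. Therefore $\htop(f)=\log D$, and {\bf (A)} cannot be omitted from Theorem \ref{t:main}.
\end{example}

\end{document}
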